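\documentclass[10pt]{amsart}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{claim}
{\par\medskip\noindent\textbf{Claim.}\ \ \ignorespaces}{\par}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Aut{\operatorname{Aut}}
\def\pr{\operatorname{pr}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\Id{\operatorname{Id}}
\def\cH{\mathcal H}
\def\cX{\mathcal X}
\def\cT{\mathcal T}
\def\cK{\mathcal K}
\def\cC{\mathcal C}
\def\ty#1{\mathbf{#1}}
\def\af#1{\tilde{\mathbf{#1}}}

\begin{document}

\title[Uniqueness of roots for all Artin groups]
{Uniqueness of roots up to conjugacy\\ for all Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

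\begin{abstract}
We prove that in an arbitrary Artin group, two elements with the same $k$-th power, $k\ne0$, are conjugate. J.~Gonz\'alez-Meneses proved this for the braid groups, and E.-K.~Lee and S.-J.~Lee for the types $\ty B_n$, $\af A_n$ and $\af C_n$.

The result follows from a stronger theorem, which allows the two elements to be twisted by a suitable automorphism of the Coxeter graph. In place of the Nielsen--Thurston classification we use actions on negatively curved spaces. These are complex hyperbolic in finite and affine type, and piecewise real hyperbolic in all other types.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a finite set and $(m_{st})_{s,t\in S}$ a Coxeter matrix. The \emph{Artin group} $A=A_S$ is generated by $S$, subject to the relations
$$
\underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\qquad(s\ne t,\ m_{st}<\infty).
$$
Adding the relations $s^2=1$ gives the \emph{Coxeter group} $W=W_S$. We also write $S$ for the Coxeter graph. A connected graph is of \emph{finite type} if $W$ is finite, of \emph{affine type} if $W$ is an affine Weyl group, and of \emph{indefinite type} otherwise.

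Our aim is the following theorem, in which the graph is unrestricted.

\begin{theorem}\label{thm:artin}
Let $A$ be any Artin group. If $\alpha,\beta\in A$ satisfy $\alpha^k=\beta^k$ for some integer $k\ne0$, then $\alpha$ and $\beta$ are conjugate in $A$.
\end{theorem}

We deduce it from a twisted statement that is better suited to induction. We first recall the closest earlier results.

\begin{theorem}[J.~Gonz\'alez-Meneses \cite{Gon03}]
Theorem~\ref{thm:artin} holds in type $\ty A_n$.
\end{theorem}

\begin{theorem}[E.-K.~Lee and S.-J.~Lee \cite{LL10}]
Theorem~\ref{thm:artin} holds in types $\ty B_n$, $\af A_n$ and $\af C_n$.
\end{theorem}

The first of these settled a conjecture of Makanin. Both rest on the Nielsen--Thurston classification of braids. The same property holds for periodic elements in finite type by Bessis \cite{Bes15}, for the complex braid groups $B(de,e,r)$ with $d\ge2$ by Corran, Lee and Lee \cite{CLL15}, and for complex braid groups of rank two by Garnier \cite{Gar24}. Theorem~\ref{thm:artin} covers in particular the affine types $\af B_n$, $\af D_n$, $\af E_n$, $\af F_4$, $\af G_2$ and every indefinite type.

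A root may normalize a parabolic subgroup and act on it by an outer automorphism. This leads us to the cosets $A\phi$ in $A\rtimes\Aut(S)$, where $\Aut(S)$ is the automorphism group of the graph.

\begin{definition}
If $S$ is affine, write $W=W_0\ltimes Q$, where $Q$ is the coroot lattice, and let $\Lambda$ be the coweight lattice. Then $W_0\ltimes\Lambda=W\rtimes\Theta$ for a subgroup $\Theta$ of $\Aut(S)$, whose elements we call \emph{special}.

For general $S$, we call $\phi\in\Aut(S)$ \emph{admissible} if the first power of $\phi$ that preserves a component $K$ is special on $K$ whenever $K$ is affine, and trivial on $K$ whenever $K$ is indefinite. There is no condition on components of finite type.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\phi\in\Aut(S)$ be admissible, and let $\alpha,\beta\in A\phi$ satisfy $\alpha^k=\beta^k$ for some integer $k\ne0$. Then $\beta=\gamma\alpha\gamma^{-1}$ for some $\gamma\in A$.
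\end{theorem}

Theorem~\ref{thm:artin} is the case $\phi=1$. It extends to infinite $S$, because $\alpha$ and $\beta$ involve only finitely many generators.

\smallskip
We add some remarks. Theorem~\ref{thm:artin} says that the $k$-th power map is injective on the conjugacy classes of every Artin group. For partially pure braids, Lee and Lee also control the strands and the linking number of the conjugating braid. We do not pursue that refinement.

The geometry we need is developed in Section~\ref{sec:curv}. It starts from the Dunkl metrics of Couwenberg, Heckman and Looijenga \cite{CHL05} and their toric analogues \cite{HL10,She18}. We show that these metrics shrink as their parameter grows, by an argument modelled on the matrix Harnack inequalities of Hamilton and Cao \cite{Ham93,Cao92}. Shrinking gives curvature bounds, in the spirit of Bowditch \cite{Bow95}. The case $\kappa=0$ of Proposition~\ref{prop:cat0} was conjectured by Allcock \cite{All13}, following Charney and Davis \cite{CD95}; see \cite{PP16} for low dimensions. Here these bounds serve as tools, and we prove them in full.

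The hypothesis on $\phi$ cannot be dropped from Theorem~\ref{thm:main}.

\begin{example}
Let $S=\{s_0,s_1,s_2,s_3\}$ be the cycle $\af A_3$, and let $\phi$ exchange $s_1,s_3$ and fix $s_0,s_2$. Choose $\gamma\in A$ with $\gamma s_2\gamma^{-1}=s_0$. Then $\alpha=s_0\phi$ and $\beta=\gamma s_2\phi\gamma^{-1}$ both have square $s_0^2$.

Let $s_1,s_3,s_0,s_2,\phi$ act on $\R^3$ as the reflections in the planes $x_1=x_2$, $x_1=-x_2$, $x_2=x_3$, $x_2+x_3=1$, $x_1=0$. They all preserve the set of integer points with even coordinate sum. The element $s_0\phi$ fixes such a point and $s_2\phi$ does not. Hence $\alpha$ and $\beta$ are not conjugate.
\end{example}

\section{Preliminaries}

\subsection{Parabolic subgroups}

For $I\subset S$, the subgroup generated by $I$ is the Artin group $A_I$ \cite{vdL83}. A subgroup $P=uA_Iu^{-1}$ is called \emph{parabolic}, and we call $uIu^{-1}$ a \emph{basis} of $P$. A parabolic subgroup contained in $A_I$ is parabolic in $A_I$ \cite{BP23}.

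\begin{lemma}\label{lem:par}
\begin{itemize}
\item[(i)] Any intersection of parabolic subgroups is parabolic.
\item[(ii)] If a nonzero power of $g\in A$ lies in a parabolic subgroup $P$, then $g\in P$.
\item[(iii)] Any two bases of a parabolic subgroup $P$ are conjugate under $P$.
\end{itemize}
\end{lemma}

In finite type, (i) and (ii) are in \cite{CGGW19}, and (iii) is in \cite{Par97,God03}. Part (i) for all Artin groups is the theorem of the preprint \cite{Ope26}. We prove the general case of all three parts at the end of Section~\ref{sec:curv}, which does not use them.

By (iii), an element $\alpha\in A\phi$ that normalizes $A_I$ can be written as
\begin{equation}\label{eq:ribbon}
\alpha=pr,\qquad p\in A_I,\quad rIr^{-1}=I .
\end{equation}
If $\phi=1$, then $r$ fixes pointwise each component of $I$ that is not of finite type. Indeed, the same is true in $W$ by Deodhar's description of normalizers \cite{Deo82}.

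Let $\Pi_I$ be the set of simple roots indexed by $I$, and suppose that $W_I$ is finite. The Garside element of a component of $I$ acts on that component by its \emph{opposition involution}. By absorbing such elements into $p$, we can arrange that the image of $r$ in $W\phi$ permutes $\Pi_I$. Conversely, if $u\in W$ permutes $\Pi_I$, then its positive lift to $A$ permutes $I$ in the same way.

\subsection{Regular elements}

A vector is \emph{regular} for a reflection group if it lies on no mirror.

\begin{theorem}[Springer {\cite[\S6]{Spr74}}]\label{thm:spr}
Let $G$ be a finite reflection group, $f$ a linear map of finite order normalizing $G$, and $\zeta$ a root of unity. Among the $\zeta$-eigenspaces of elements of $Gf$, the maximal ones form a single $G$-orbit. Any two elements of $Gf$ that have regular $\zeta$-eigenvectors are conjugate under $G$.
\end{theorem}

\subsection{Ramified covers}

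Let $S$ be connected of finite or affine type. Let $V$ be the complexification of the Euclidean space on which $W$ acts, and let $Y\subset V$ be the complement of the mirrors. Then $\pi_1(Y/W)=A$ \cite{vdL83}. Let $X$ be the metric completion of the universal cover of $Y$, with projection $\pr:X\to V$. The group $A\rtimes\Aut(S)$ acts on $X$, and $X$ is simply connected.

The injectivity of the maps $A_I\to A$ gives the following standard description; see \cite{All13}. The stabilizer $P_x\subset A$ of a point $x$ is a parabolic subgroup. It maps onto the stabilizer $\prod W_j$ of $\pr(x)$, where the $W_j$ are finite and irreducible. Near $x$, the space $X$ is the product $L\times\prod X_j$, where $L$ is the stratum through $\pr(x)$ and $X_j$ is the space associated with $W_j$. Over each stratum, $\pr$ is a covering and $P_x$ is locally constant. The pure Artin group is transitive on each fibre of $\pr$.

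In finite type, $X$ is a cone with apex $0$. Scalar multiplication lifts to a free action of the universal cover $\C$ of $\C^*$ on $X\setminus\{0\}$, commuting with $A\rtimes\Aut(S)$. We write $R_\theta$ for the lift of $e^{i\theta}$, so that $R_{2\pi}$ is the central element $\Delta^2$.

\subsection{Local geodesics}\label{ss:geod}

Our references for metric geometry are \cite{BH99} and \cite[Chapter 9]{AKP24}. In a complete locally CAT(1) length space, a local geodesic of length less than $\pi$ follows any small motion of its endpoints, uniquely and continuously. This is the no-conjugate-point theorem. Applied to the initial segments of a path $c$ of length less than $\pi$, it straightens $c$ to a local geodesic $[c]$ with the same endpoints.

The geodesic $[c]$ depends continuously on $c$, equals $c$ if $c$ is a local geodesic, and is homotopic to $c$ through paths no longer than $c$. Thus $[c]=[c']$ if and only if $c$ and $c'$ are homotopic, relative to their endpoints, through paths of length less than $\pi$. By patchwork globalization, the space is CAT(1) if local geodesics of length less than $\pi$ are determined by their endpoints. In a locally CAT(0) space no bound on the length is needed, and the length of a local geodesic is a convex function of its endpoints.

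\begin{lemma}\label{lem:deform}
Let $(d_t)_{t\in[0,1]}$ be complete locally {\rm CAT(1)} length metrics on a set, varying continuously in the bi-Lipschitz sense. Let $c_t,c_t'$ be continuous families of paths such that $c_t$ and $c'_t$ have the same endpoints and $d_t$-length at most $l<\pi$. If $[c_t]_t=[c'_t]_t$ for one $t$, then this holds for all $t$.
\end{lemma}

\begin{proof}
Fix $t$ and let $s$ be close to $t$. If $c_s$ and $c_s'$ have the same straightening for one of $d_s,d_t$, then they are homotopic through paths of length at most $(l+\pi)/2$ in that metric. These paths have length less than $\pi$ in the other metric. So $[c_s]_s=[c'_s]_s$ is equivalent to $[c_s]_t=[c'_s]_t$. By continuity and local uniqueness, the latter is equivalent to $[c_t]_t=[c'_t]_t$.
\end{proof}

In all our actions, each point has a neighbourhood that meets its $g$-translate only if $g$ fixes the point. On a cocompact subset, a Lebesgue number then bounds from below the displacement of any element without fixed points. In a complete CAT($-1$) space, an isometry with positive translation length has a unique axis.

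\section{Spaces of negative curvature}\label{sec:curv}

\subsection{Dunkl metrics}

Let $S$ be connected of finite type, and let $n=\dim V$. For each mirror $H$, let $\ell_H$ be a linear form defining it and $p_H$ the orthogonal projection onto $H^\perp$. Then $\sum p_H=\kappa_0^{-1}\Id$, where $2/\kappa_0$ is the Coxeter number. The number $\kappa_0$ increases strictly when we pass to a proper connected subgraph. Put
$$
\Omega=\sum_H d\log\ell_H\otimes p_H,\qquad \nabla=d-\kappa\Omega .
$$
The \emph{Dunkl connection} $\nabla$ on $Y$ is flat and torsion-free. Let $e$ be the Euler field. For $\kappa\ne\kappa_0$, put $Z=e/(1-\kappa/\kappa_0)$ and $b=1/(\kappa_0-\kappa)$. Then
$$
\nabla Z=\Id,\qquad \Omega(v)Z=\Omega(Z)v=bv .
$$
Thus $Z$ is the position vector in suitable flat coordinates.

\begin{theorem}[{\cite[\S3, in particular Theorem 3.1]{CHL05}}]\label{thm:CHL}
Let $n\ge2$. For some $\varepsilon>0$ there is a real-analytic family of $W$-invariant $\nabla$-flat Hermitian forms $h=h_\kappa$ on $Y$, $0\le\kappa<\kappa_0+\varepsilon$, with $h_0$ the standard form. The form $h$ is positive definite for $\kappa<\kappa_0$, and semidefinite with kernel $\C e$ for $\kappa=\kappa_0$. For $\kappa>\kappa_0$ it has signature $(n-1,1)$, and $h(e,e)<0$.
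\end{theorem}

For $n=1$ we take $h=|z|^{-2\kappa}|dz|^2$ with $\kappa<1$. For $\kappa<\kappa_0$ the monodromy is irreducible, so $h$ is unique up to a scalar. Hence the family is invariant under $\Aut(S)$.

We need a local normal form, as in \cite[\S2]{CHL05}, with control of the parameters. Let $\prod W_j$ act on $L\times\prod V_j$, and let $0\le\kappa<\min_j\kappa_0(W_j)$. Let $\nabla^\circ$ be the product of the trivial connection on $L$ and the Dunkl connections on the $V_j$. Let $\|\cdot\|$ be the norm of $|dz|^2\oplus\bigoplus h^j$.

Call a tensor field near the origin \emph{tame} if it is invariant and holomorphic across the mirrors. For a tame vector field $U$ and a tame endomorphism field $N$, both $p_HU$ and $[p_H,N]$ vanish on $H$. Hence $\nabla^\circ U$ and $\nabla^\circ N$ are tame.

\begin{lemma}\label{lem:normal}
\begin{itemize}
\item[(i)] If $\nabla$ is flat and torsion-free and $\nabla-\nabla^\circ$ is tame, then $\nabla=F^*\nabla^\circ$ for an equivariant germ $F$ of a biholomorphism. The germ depends analytically on parameters.
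\item[(ii)] If $U$ is a tame vector field, then $\|\nabla^\circ U\|$ and $\|\nabla^\circ\nabla^\circ U\|$ are bounded near the origin, locally uniformly in parameters. So are the norms of constant covectors.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $E$ be the Euler field at the origin. Then $\nabla^\circ_E=E-D$, where $D$ is a constant matrix with eigenvalues in $[0,1)$. Hence $m-D$ and $m-\operatorname{ad}D$ are invertible for all integers $m\ge1$. It follows that there is a unique holomorphic gauge transformation $G$ with $G(0)=1$ and $G^{-1}\nabla_EG=\nabla^\circ_E$. By uniqueness it is tame.

The holomorphic $1$-form $\Xi=G^{-1}\nabla G-\nabla^\circ$ kills $E$. By flatness it is annihilated by $\mathcal L_E-\operatorname{ad}D$, so $\Xi=0$. Since $\nabla$ is torsion-free, the vector-valued $1$-form $G^{-1}$ is $\nabla^\circ$-closed. Solving along $E$ in the same way, we get $G^{-1}=\nabla^\circ\zeta_1$ for a tame vector field $\zeta_1$. It agrees to first order with $\zeta_0=(1-D)^{-1}E$, which satisfies $\nabla^\circ\zeta_0=\Id$.

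As $y$ runs over the $\nabla^\circ$-parallel covectors, the functions $y(\zeta_0)$ and $y(\zeta_1)$ are flat coordinates for $\nabla^\circ$ and $\nabla$ respectively. We now use Moser's trick. Put $\zeta_s=(1-s)\zeta_0+s\zeta_1$. The functions $y(\zeta_s)$ are constant along the flow of the tame field $-(\nabla^\circ\zeta_s)^{-1}(\zeta_1-\zeta_0)$. The inverse of its time-one map is $F$.

(ii) By (i), near a generic point of a mirror the metric has the form $|dz'|^2+|u|^{-2\kappa}|du|^2$. The only components with an unbounded weight have a normal output and no normal input. They are odd in $u$, so they are $O(|u|)$. Hence the norms are bounded there. The norms are plurisubharmonic off the mirrors, so they extend plurisubharmonically across these points and then across codimension two. The maximum principle, on discs whose boundaries lie in a fixed compact set off the mirrors, gives the uniform bound.
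\end{proof}

Apply the lemma at a point of $V\setminus\{0\}$. In the resulting chart, $h$ is the sum of a constant form $h^L$ on $L$ and multiples of the $h^j$. These multiples are positive for $\kappa\le\kappa_0$, since the kernel at $\kappa_0$ is spanned by an invariant parallel field and so is tangent to $L$. They stay positive slightly beyond $\kappa_0$. After rescaling the $V_j$, we have
\begin{equation}\label{eq:product}
h=h^L\oplus\bigoplus h^j,\qquad Z=Z_L+\sum Z_j .
\end{equation}
For $\kappa<\kappa_0$, it follows by induction that completing the universal cover of $(Y,h)$ gives $X$ again, with the same local product structure. We denote this metric cone by $X_\kappa$.

For $\kappa<\kappa_0$, let $|\cdot|$ be the norm of $h$, let $\varrho$ be the $h$-distance to the mirrors, and put
$$
q(v)=h(\Omega(v)v,Z).
$$

\begin{lemma}\label{lem:flow}
Let $0\le\kappa<\kappa_0$.
\begin{itemize}
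\item[(i)] We have $|\Omega|\le C/\varrho$ and $|q(v)|\le C|v|^2$, with $C$ locally uniform in $\kappa$. For $v\perp Z$, the second bound holds with $C$ independent of $\kappa$.
\item[(ii)] There is an equivariant flow on $Y$, with time parameter $\kappa$, that preserves $|Z|$ and transports tangent vectors so that
$$
\frac{d}{d\kappa}|v|^2=\re q(v)-b|v|^2 .
$$
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being explicit. By homogeneity and compactness, it is enough to prove the estimates in a chart $F$ as in \eqref{eq:product}. A dot denotes $\partial/\partial\kappa$.

(i) The field $U=\dot F\circ F^{-1}$ is tame. Differentiating $\nabla=F^*\nabla^\circ$, we get
\begin{equation}\label{eq:Omega}
\Omega=\bigoplus\Omega^j-\nabla\nabla U,\qquad q(v)=\sum q_j(v)-\vartheta(\nabla_v\nabla_vU),
\end{equation}
where $\vartheta=h(\cdot,Z)$. Induction and Lemma~\ref{lem:normal} give the locally uniform bounds.

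Now let $\kappa$ approach $\kappa_0$. The field $(1-\kappa/\kappa_0)Z_L$ is analytic in $\kappa$, and at $\kappa_0$ it lies in the kernel of $h^L$. So $\vartheta$ extends analytically to $\kappa_0$, with $\|\vartheta\|$ bounded, and therefore $|q(v)|\le C\|v\|^2$.

The real function $\vartheta(e)=(1-\kappa/\kappa_0)h(Z,Z)$ has $(1,0)$-differential $(1-\kappa/\kappa_0)\vartheta$, so it is constant when $\kappa=\kappa_0$. Suppose that this constant is zero. Then $h(Z,Z)$ extends analytically to $\kappa_0$, where it changes sign and so vanishes identically. Its Levi form $h$ then vanishes too, which is false. Hence $\vartheta(e)\ne0$, and $h+|\vartheta|^2\ge C^{-1}\|\cdot\|^2$ near $\kappa_0$. On $\ker\vartheta$ this gives the uniform bound.

(ii) Define the Hermitian endomorphism $B$ by $\dot h=-h(B\cdot,\cdot)$. Differentiating the equation $\nabla h=0$ in $\kappa$ gives $\nabla_vB=\Omega(v)+\Omega(v)^*$. Let $\xi=\frac12BZ-bZ$. Then
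$$
(\dot h+\mathcal L_\xi h)(v,v)=-h(Bv,v)+2\re h(\nabla_v\xi,v)=\re q(v)-b|v|^2 .
$$
Since $\dot Z=bZ$, we also have $(\partial_\kappa+\xi)|Z|^2=0$. It remains to show that trajectories of $\xi$ do not reach the mirrors.

Normalize the chart so that $h^L$ is standard, and put $N=\nabla U$. Then $B=\bigoplus B_j-N-N^*$. In the chart, trajectories have velocity $\xi+U=\sum\xi_j+\xi'$, where
$$
\xi'=U-\tfrac12(N+N^*)Z-bZ+\sum b_jZ_j .
$$
By induction and (i), the flows of the $\xi_j$ are complete and bi-Lipschitz. So they change $\log\varrho$ at a bounded rate.

The invariant field $\xi'$ has bounded covariant derivative, by Lemma~\ref{lem:normal}. A shortest path from a point to the mirrors meets its terminal stratum orthogonally, and $\xi'$ has a limit along this path. The limit is fixed by the local monodromy, because that monodromy is represented by arbitrarily short loops. Hence the limit is tangent to the stratum, and the first variation formula gives $|\xi'\varrho|\le C\varrho$. Thus $\log\varrho$ changes at a bounded rate along every trajectory.
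\end{proof}

The next estimate says that this flow does not increase lengths.

\begin{proposition}\label{prop:key}
For $0\le\kappa<\kappa_0$ and every tangent vector $v$, we have $|q(v)|\le b|v|^2$.
\end{proposition}

\begin{proof}
Regard $\Omega$ as the tensor $h(\Omega(u)v,x)$. In flat unitary coordinates its components are holomorphic and homogeneous of degree $-1$. Let $\square=\sum\partial_i\bar\partial_i$ act on components.

By Lemma~\ref{lem:flow}, $(Y,h)$ is bi-Lipschitz to $(Y,h_0)$ by a map that preserves the strata. So the mirrors have zero capacity, and the scalar heat kernel has a Gaussian upper bound \cite{Aro67}. Since $|\Omega|\le C/\varrho$, the function $(1-\square)^{-1}|\Omega|$ is bounded. It dominates the solutions of
$$
(1-\square)\sigma=\Omega
$$
with zero boundary values on an exhaustion of $Y$. Hence this equation has a bounded solution $\sigma$ on $Y$.

A locally Lipschitz function $\psi\ge0$ with $\square\psi\ge\psi$ satisfies
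\begin{equation}\label{eq:cutoff}
4\int\chi^2\psi^2\le\int|d\chi|^2\psi^2\qquad(\chi\in C_c^\infty(Y)).
\end{equation}
If $\psi$ is bounded, we may let $\chi$ tend to $e^{-|Z|}$, and we conclude that $\psi=0$. So $\sigma$ is unique, and hence $W$-invariant.

Let $T=\bar\partial\sigma$ be the antiholomorphic covariant derivative of $\sigma$. Let $\cC$ be the closed convex cone generated by the tensors $\ell\otimes\ell\otimes\bar\ell\otimes\bar\ell$, where $\ell$ is a complex linear form on the tangent space.

\begin{claim}
$T$ takes its values in $\cC$.
\end{claim}

\begin{proof}[Proof of Claim]
We have $\square T=T$, and $\cC$ is parallel. So the distance $\psi$ from $T$ to $\cC$ satisfies $\square\psi\ge\psi$. Caccioppoli's inequality for the bounded tensor $\sigma$ gives
\begin{equation}\label{eq:cacc}
\int_{B_r}\psi^2\le\int_{B_r}|T|^2\le Cr^{2n-2}
\end{equation}
on every ball of radius $r\le1$, including balls that meet the mirrors.

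We first show that $\psi$ is bounded near a generic point of a mirror. Take flat coordinates $(w,z')$ in which the reflection acts by $w\mapsto e^{2\pi i/\nu}w$, where $\nu=2/(1-\kappa)\ge2$. By \eqref{eq:Omega}, the tensor $\Omega$ is $\frac{\nu}{2w}\,dw\,dw\,d\bar w$ plus a bounded tensor. Put
$$
\sigma'=\sigma+\tfrac\nu2\,\bar w\log|w|^2\,dw\,dw\,d\bar w .
$$
Then $\sigma'$ and $\square\sigma'$ are bounded, and
$$
T=\bar\partial\sigma'-\tfrac\nu2(\log|w|^2+1)\,dw\,dw\,d\bar w\,d\bar w .
$$
The last term, with its sign, lies in $\cC$ for small $w$.

Mollify $\sigma'$ in the variables $z'$. Then its $z'$-derivatives are bounded, and hence so is $\partial_w\partial_{\bar w}\sigma'$. Let $f$ be a component of $\partial_{\bar w}\sigma'$, with $z'$ fixed. It is square integrable, $\partial_wf$ is bounded, and
$$
f(e^{2\pi i/\nu}w)=e^{2\pi is/\nu}f(w)\qquad\text{for some }s\in\{-1,0,1,2\}.
$$
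Write $f=\bar w^{\mu_0}\tilde f(w^\nu)$ with $0\le\mu_0<\nu$, and take the Cauchy transform of $\partial\tilde f$. This gives a function $f_0=O(|w|^{\mu_0}+|w\log|w||)$ with the same symmetry as $f$ and with $\partial_wf_0=\partial_wf$.

Now $f-f_0$ is a series in powers $\bar w^\mu$ with $\mu\in-s+\nu\Z$. Square integrability forces $\mu>-1$. Since $\nu\ge2$, none of these exponents lies in $(-1,0)$. So $f$ is bounded, locally uniformly in $z'$.

It follows that the distance from the mollified $T$ to $\cC$ is bounded, and so it is a subsolution across the mirror. Moser's local estimate and \eqref{eq:cacc} bound it independently of the mollification. Hence $\psi$ is locally bounded.

The remaining strata have real codimension at least four. By \eqref{eq:cacc}, the integral of $\psi^2$ over their $r$-neighbourhood is locally $O(r^2)$. So logarithmic cutoffs, first at the mirrors and then at these strata, make a vanishing contribution to the right side of \eqref{eq:cutoff}. The integral of $\psi^2$ over large balls grows polynomially. We may therefore again take $\chi=e^{-|Z|}$, and $\psi=0$.
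\end{proof}

For $t>0$, let $\sigma_t$ be the bounded solution of $(1-t\square)\sigma_t=\Omega$, and put $T_t=\bar\partial\sigma_t$. By homogeneity and uniqueness,
$$
\sigma_{|\lambda|^2t}(\lambda Z)=\lambda^{-1}\sigma_t(Z).
$$
Thus $T_t\in\cC$ and $|\sigma_t|\le Ct^{-1/2}$. Differentiating in $\bar\lambda$ gives $t\,\partial_t\sigma_t=-T_t(\cdot,\cdot,\cdot,\bar Z)$. The difference $\sigma_t-\Omega$ is killed by $1-t\square$ and is $O(t^{-1/2})$ on any closed ball in $Y$. So it tends to zero at the centre as $t\to0$. Hence
$$
h(\Omega(u)v,x)=\int_0^\infty T_t(u,v,\bar x,\bar Z)\,\frac{dt}t .
$$
Every tensor in $\cC$ satisfies $|T(v,v,\bar Z,\bar Z)|\le T(v,Z,\bar v,\bar Z)$. Therefore $|q(v)|\le h(\Omega(v)Z,v)=b|v|^2$.
\end{proof}

\begin{proposition}\label{prop:cat0}
In finite type, $X_\kappa$ is {\rm CAT(0)} for $0\le\kappa<\kappa_0$. In affine type, $X$ is {\rm CAT(0)}.
\end{proposition}

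\begin{proof}
We show by induction on $n$ that the link $\{|Z|=1\}$ of $X_\kappa$ is CAT(1). For $n=1$ it is a line. For $n\ge2$ it is simply connected, and it is locally CAT(1) by \eqref{eq:product}.

Identify the links for different values of $\kappa$ by the flow of Lemma~\ref{lem:flow}. Their metrics vary continuously in the bi-Lipschitz sense, and they do not increase, by Proposition~\ref{prop:key}. A vector tangent to the link has the form $v=i\lambda Z+u$, with $\lambda$ real and $u\perp Z$. Then $q(v)=-b\lambda^2+q(u)$, so
$$
\frac d{d\kappa}|v|^2\le-(b-C)|v|^2
$$
with $C$ independent of $\kappa$. The integral of $b$ diverges at $\kappa_0$. So all lengths shrink by a uniform factor that tends to zero as $\kappa\to\kappa_0$.

Take two local geodesics of length less than $\pi$ with the same endpoints. They are homotopic through paths of bounded length, and these paths become shorter than $\pi$ near $\kappa_0$. By Lemma~\ref{lem:deform}, the two geodesics coincide.

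In affine type, $X$ is now locally CAT(0), and the Cartan--Hadamard theorem applies.
\end{proof}

\subsection{Complex hyperbolic metrics}

Let $\cK$ be a product of a Hermitian vector space and cones $X_{j,\kappa}$. It is a CAT(0) cone. Put $\langle z,z'\rangle=\frac12(|z|^2+|z'|^2-d(z,z')^2)$. Then $-\langle z,\cdot\rangle$ is convex and positively homogeneous. On $\C\times\cK$, put
$$
\langle(\lambda,z),(\lambda',z')\rangle=-\re\lambda\bar\lambda'+\langle z,z'\rangle ,
$$
and let $\rho_\theta$ be the flow that multiplies flat coordinates by $e^{i\theta}$. For $x,y$ near $(1,0)$ with $\langle x,x\rangle=\langle y,y\rangle=-1$, define
$$
\cosh\delta(x,y)=\max_{|\theta|\le1}\bigl(-\langle x,\rho_\theta y\rangle\bigr).
$$
For nearby regular points, this is the complex hyperbolic distance between their orbits.

\begin{lemma}\label{lem:hyp}
Near $(1,0)$, the function $\delta$ is a {\rm CAT($-1$)} metric on the space of local orbits of the flow. If the orbit of $(\sqrt{1+|z|^2},z)$ is identified with $z$, then $\delta/d\to1$ at the origin.
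\end{lemma}

\begin{proof}
For $x=(\lambda,z)$ and $y=(\lambda',z')$ with $\lambda,\lambda'>0$, we have
$$
-\langle x,\rho_\theta y\rangle=1-\lambda\lambda'(1-\cos\theta)-\tfrac12(\lambda-\lambda')^2+\tfrac12d(z,\rho_\theta z')^2 .
$$
Moreover $d(z',\rho_\theta z')\le|\theta||z'|$ and $|\lambda-\lambda'|\le\max(|z|,|z'|)\,d(z,z')$. So the maximum is attained at a small $\theta$, it depends only on the orbits, and $\delta/d\to1$.

Choose representatives $y,y'$ for which the maximum is attained at $\theta=0$, and put $l=\delta(y,y')$. Follow the product geodesic from $y$ to $y'$, and rescale its points to have square norm $-1$. With a suitable parameter $s\in[0,l]$, convexity and homogeneity show that these points $m_s$ satisfy
$$
\sinh l\,\cosh\delta(x,m_s)\le\sinh(l-s)\cosh\delta(x,y)+\sinh s\,\cosh\delta(x,y').
$$
If $l>\delta(x,y)+\delta(x,y')$, the choice $s=\delta(x,y)$ gives $\cosh\delta(x,m_s)<1$, which is impossible. So $\delta$ is a metric. Taking $x=y$ and $x=y'$ shows that $m_s$ is a geodesic. The displayed inequality is then the CAT($-1$) comparison.
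\end{proof}

The flow and the pairing of nearby points do not depend on the product chart. So these local metrics glue to a length metric whenever $h$ has signature $(*,1)$, $h(Z,Z)<0$, and \eqref{eq:product} holds.

\begin{proposition}\label{prop:finite}
Let $S$ be connected of finite type with $n\ge2$. Then $\cH=(X\setminus\{0\})/\C$ carries a complete {\rm CAT($-1$)} metric invariant under $A\rtimes\Aut(S)$. Each element of this group has a fixed point or a unique axis.
\end{proposition}

\begin{proof}
Take $\kappa$ slightly larger than $\kappa_0$. By Theorem~\ref{thm:CHL} and \eqref{eq:product}, the vector $Z_L$ is negative, and we choose the first coordinate along it. Lemma~\ref{lem:hyp} makes $\cH$ locally CAT($-1$). The action is cocompact, so $\cH$ is complete. It is also simply connected. Now apply the Cartan--Hadamard theorem and the end of \S\ref{ss:geod}.
\end{proof}

If an element fixes a connected subset of $\cH$ pointwise, then it acts on the preimage of that subset as a single rotation $R_\theta$. Indeed, $\theta$ varies continuously, and $e^{i\theta}$ is an eigenvalue of an element of $W\rtimes\Aut(S)$.

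In affine type, we call $|\im\pr(x)|$ the \emph{height} of $x\in X$. We only need a metric up to a given height.

\begin{proposition}\label{prop:affine}
Let $S$ be affine with $n=\dim V\ge2$, and let $R>0$. For all sufficiently small $\kappa>0$, the set of points of height less than $R$ carries an $A\rtimes\Theta$-invariant length metric $d_\kappa$ with the following properties.
\begin{itemize}
\item[(i)] It is locally {\rm CAT($-\epsilon^2$)} for some $\epsilon>0$. For each $R'<R$, the set of points of height at most $R'$ is complete.
\item[(ii)] The map $\pr$ is $2$-Lipschitz. On compact subsets of the regular part, $d_\kappa$ converges to the Euclidean metric as $\kappa\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
We use the connection of \cite{HL10,She18}. The mirrors are given by $r(z)\in\Z$, for $r$ in a root system $\Phi$. Put
$$
\Omega=\sum_{r>0}\pi\cot(\pi r(z))\,dr\otimes p_r .
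$$
Near a mirror $H$, this form is $d\log\ell_H\otimes p_H$ plus an invariant holomorphic form, whose values on $TH$ commute with $p_H$. So $[\Omega(u),\Omega(v)]$ has no poles. It is bounded by the maximum principle, and hence constant. Its values are antisymmetric, and $W_0$ acts irreducibly on $\bigwedge^2V$. Therefore
$$
[\Omega(u),\Omega(v)]x=\mu\bigl((v\cdot x)u-(u\cdot x)v\bigr)
$$
for a constant $\mu$, where the dot is the invariant bilinear form.

On $Y\times\C$, with last coordinate $t$ and $Z=\partial_t$, define
$$
\nabla Z=\Id,\qquad\nabla_uv=-\kappa\Omega(u)v-\kappa^2\mu\,(u\cdot v)Z
$$
for constant vectors $u,v$ in $V$. The torsion-free connection so defined is flat, by the preceding identity. Lemma~\ref{lem:normal} applies to it at every point.

The flat coordinates $f$ with $Zf=f$ form a space of dimension $n+1$. For $\kappa=0$ it consists of the affine functions multiplied by $e^t$. By Lemma~\ref{lem:normal}, each $s\in S$ acts on it as a complex reflection with eigenvalue $\zeta=e^{\pm i\pi(1-\kappa)}$. Its eigenvector $f_s$ is a deformation of the simple affine root, so the $f_s$ form a basis. Write
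$$
sf_{s'}=f_{s'}-(1-\zeta)G_{ss'}f_s .
$$
The braid relations and continuity at $\kappa=0$ give
$$
G_{ss'}G_{s's}=\frac{\cos^2(\pi/m_{ss'})}{\cos^2(\pi\kappa/2)}\qquad(s\ne s'),
$$
and both factors vanish if $m_{ss'}=2$. We can rescale the $f_s$ so that $G$ is real and symmetric. This is automatic when $S$ is a tree. When $S$ is a cycle, it follows from the symmetry of $\nabla$ that reverses the cycle.

The Hermitian form with Gram matrix $G$ is then $A$-invariant. It is unique up to a scalar, so it is also $\Theta$-invariant. The matrix $G$ has exactly one negative eigenvalue, namely $-\epsilon^2=1-1/\cos(\pi\kappa/2)$. The dual form is a flat form on $Y\times\C$, and
$$
h=-\epsilon^{-2}|df|^2+h',
$$
where $f$ corresponds to the negative eigenvector. As $\kappa\to0$, the function $f$ tends to a nonzero multiple of $e^t$, and $h'$ induces in the limit a Euclidean metric on $V$.

The points of height at most $R$ form a cocompact set. So for small $\kappa$ we have $h(Z,Z)<0$ over all of them. The proper principal submatrices of $G$ are positive definite, so \eqref{eq:product} holds. Let $d_\kappa$ be the metric of Lemma~\ref{lem:hyp}, multiplied by a suitable constant times $\epsilon^{-1}$. Then (i) and the convergence in (ii) follow.

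Finally, consider a constant covector on $V$ in the chart \eqref{eq:product}. Its components along $L$ are holomorphic, and its other components have bounded plurisubharmonic norms, as in Lemma~\ref{lem:normal}. So the maximum principle extends the Lipschitz bound for $\pr$ from compact regular sets up to the mirrors.
\end{proof}

\subsection{Artin complexes}

Let $S$ be arbitrary. The simplices of the \emph{Artin complex} $\cX_S$ are the cosets $uA_I$ with $I\subsetneq S$, ordered by reverse inclusion. The link of $uA_I$ is $\cX_I$. The complex is simply connected for $|S|\ge3$ \cite{CMV23}, and it is a tree in type $\af A_1$.

Let $M$ be the matrix with zero diagonal and with entries $2\cos(\pi/m_{st})$ elsewhere. Let $\lambda_S$ be its largest eigenvalue. A connected graph is of finite, affine or indefinite type according as $\lambda_S<2$, $\lambda_S=2$ or $\lambda_S>2$. For $\lambda>\lambda_S$, let $\cX_S(\lambda)$ be the complex in which each top simplex is the spherical simplex whose normals have Gram matrix $\lambda-M$.

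\begin{proposition}\label{prop:complex}
\begin{itemize}
\item[(i)] If $\lambda\ge2$ and $\lambda>\lambda_S$, then $\cX_S(\lambda)$ is {\rm CAT(1)}.
\item[(ii)] In affine type, $\cX_S$ has an invariant {\rm CAT(0)} metric. In indefinite type, it has an invariant {\rm CAT($-1$)} metric.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We use induction on $|S|$. Disconnected graphs give spherical joins, so we may assume that $S$ is connected and $|S|\ge2$. The complex is then locally CAT(1).

We first shrink the simplex. Its cone is $\R_{\ge0}^S$ with the quadratic form $K=(\lambda-M)^{-1}$, whose entries are positive. Put $\lambda'=\lambda-\varepsilon$. The linear map $x\mapsto x-\frac\varepsilon2Kx$ is an isometry from the $\lambda$-norm to the $\lambda'$-norm, up to $O(\varepsilon^2)$. Follow it by the nearest-point projection onto the cone. The result is
$$
f(x)=x-\tfrac\varepsilon2Kx+(\lambda'-M)y,\qquad y\ge0,\quad y_sf(x)_s=0 .
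$$
If $f(x)_s>0$, then $y_s=0$ and so $f(x)_s\le x_s$. Hence $f$ maps each face into itself. It moves points by $O(\varepsilon)$, changes norms by $O(\varepsilon^2)$, and is $(1+O(\varepsilon^2))$-Lipschitz. Normalize $f$ to a map of spherical simplices, iterate, and let $\varepsilon\to0$. By the Arzel\`a--Ascoli theorem we obtain a continuous family of simplex-preserving $1$-Lipschitz maps $\cX_S(\lambda)\to\cX_S(\lambda')$, for $\lambda_S<\lambda'\le\lambda$, starting at the identity.

Take two local geodesics of length less than $\pi$ with the same endpoints. By Lemma~\ref{lem:deform}, it suffices to show that their images have the same straightening for some $\lambda'\ge2$.

Suppose that $\lambda_S<2$, and take $\lambda'=2$. The cone over $\cX_S(2)$ is the preimage of the real points of $V$ in $X$. The maps $x+iy\mapsto x+isy$, for $0<s\le1$, lift to $X$. As $s\to0$ they converge to a $1$-Lipschitz retraction onto this preimage. So the cone is CAT(0), by Proposition~\ref{prop:cat0}.

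Suppose that $\lambda_S\ge2$. The diameter of the simplex tends to zero as $\lambda'\to\lambda_S$, by the Perron--Frobenius theorem. Straighten the two images inside each simplex, slide their vertices back to their original positions, and then use a fixed piecewise linear homotopy. All the paths involved consist of a bounded number of segments. Hence they are shorter than $\pi$ when $\lambda'$ is close to $\lambda_S$.

(ii) In affine type, use the Euclidean simplex with Gram matrix $2-M$. In indefinite type, choose $\lambda<\lambda_S$ larger than $2$ and larger than $\lambda_I$ for all $I\subsetneq S$. Then $\lambda-M$ is the Gram matrix of a compact hyperbolic simplex. In both cases the links are CAT(1) by (i), and the Cartan--Hadamard theorem applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:par}]
We follow the inductive method of Cumplido, Martin and Vaskou \cite{CMV23}. We may assume that $S$ is connected and not of finite type, and that the subgroups in question are proper. They are then stabilizers of points of the CAT(0) space $\cX_S$. Along a geodesic, the stabilizers form a finite sequence $P_0,\dots,P_m$ in which consecutive terms are nested. An element of $P_0\cap P_m$ lies in every $P_i$. The lemma holds in each $P_i$ by induction on $|S|$.

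For (i), intersect the $P_i$ one at a time. This suffices, since chains of parabolic subgroups have bounded length.

For (ii), the element $g$ has a finite orbit and hence a fixed point. Join this point to a point with stabilizer $P$. The given power of $g$ lies in every $P_i$, so $g\in P_i$ implies $g\in P_{i+1}$.

For (iii), let $x$ be a point of the open simplex $uA_I$ that is fixed by $P$. Some of the sets $vIv^{-1}$, $v\in uA_I$, contain a basis of $P$. By induction, all the bases obtained in this way are conjugate under $P$. Their class does not change when $x$ moves to a face, so it is constant along geodesics fixed by $P$. Every basis of $P$ arises from some such $x$.
\end{proof}

\section{Uniqueness of roots up to conjugacy}

We prove Theorem~\ref{thm:main} by induction on the size of the largest component of $S$. Lemma~\ref{lem:comp} reduces it to connected graphs. We then consider the action of $g=\alpha^k=\beta^k$ on the spaces of Section~\ref{sec:curv}.

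If $g$ has an axis, then $\alpha$ and $\beta$ agree along it, and Lemma~\ref{lem:red} applies. In affine type the axis may escape to infinite height, and Lemma~\ref{lem:aff} deals with this. If $g$ has a fixed point, we first move $\alpha$ and $\beta$ into one coset of a parabolic subgroup. This is done in Lemma~\ref{lem:ell}, after three preparatory lemmas.

\begin{lemma}\label{lem:comp}
If Theorem~\ref{thm:main} holds for each component of $S$, then it holds for $S$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ permutes the $m$ components cyclically. Let $K$ be one of them. Every $\alpha\in A\phi$ is conjugate under $A$ to $p\phi$ for some $p\in A_K$. Its $A$-conjugacy class is determined by the $A_K$-conjugacy class of the $K$-component of $\alpha^m$, which lies in $A_K\phi^m$. The $K$-components of $\alpha^m$ and $\beta^m$ have the same $k$-th power.
\end{proof}

From now on, $S$ is connected with $|S|\ge2$, and the theorem is assumed for all graphs whose components are smaller than $S$. We take $k>0$, and we are free to replace $k$ by a multiple.

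\begin{lemma}\label{lem:red}
Let $\phi$ be admissible and $\alpha,\beta\in A\phi$. Suppose that $\alpha$ normalizes a proper parabolic subgroup $P$, that $\beta\in P\alpha$, and that $\alpha^k$ and $\beta^k$ are conjugate under $P$. Then $\alpha$ and $\beta$ are conjugate under $P$.

In particular, this applies if $\alpha^k=\beta^k$ and the two elements agree on a nonempty $\alpha$-invariant set of points of $X$ or $\cX_S$ with proper stabilizers.
\end{lemma}

\begin{proof}
We may assume that $P=A_I$ and $\alpha^k=\beta^k$. By \eqref{eq:ribbon}, we have $\alpha=pr$ and $\beta=p'r$, where $r$ acts on $I$ by an automorphism $\psi$. Either $\phi=1$ or $W_I$ is finite, so $\psi$ is admissible. The equation $\alpha^k=\beta^k$ gives $(p\psi)^k=(p'\psi)^k$, and the induction hypothesis applies.

For the last assertion, let $P$ be the pointwise stabilizer of the set. It is parabolic by Lemma~\ref{lem:par}.
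\end{proof}

\begin{lemma}\label{lem:axis}
Let $S$ be of finite type, and let $\alpha,\beta\in A\rtimes\Aut(S)$. If $\alpha^k=\beta^k$ has an axis in $\cH$, then $\alpha$ and $\beta$ agree on the preimage of this axis in $X$.
\end{lemma}

\begin{proof}
Both elements translate the unique axis by the same amount. So $\beta=R_\theta\alpha$ on its preimage, for some $\theta$. Taking $k$-th powers gives $\theta=0$.
\end{proof}

\begin{lemma}\label{lem:aff}
Let $S$ be affine, and let $\alpha,\beta$ be as in Theorem~\ref{thm:main}. If $g=\alpha^k$ fixes no point of $X$, then $\alpha$ and $\beta$ are conjugate under $A$.
\end{lemma}

\begin{proof}
Since $X$ is CAT(0), no power of $g$ fixes a point, and we may assume that $g\in A$. In type $\af A_1$, the element $g$ then has an axis in the tree $\cX_S$, and Lemma~\ref{lem:red} applies. So let $\dim V\ge2$.

The regular part of $X$ is simply connected, and $g$ commutes with $\alpha$ and $\beta$. So in the regular part we can choose a piecewise smooth path $x(s)$ with $x(s+1)=gx(s)$, together with $g$-equivariant families of paths from $x(s)$ to $\alpha x(s)$ and to $\beta x(s)$. Let $C$ exceed the Euclidean lengths of the paths in these families. Call a point \emph{good} if it is joined to its images under $\alpha$ and $\beta$ by paths whose projections to $V$ have length at most $2C$.

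\smallskip\noindent
\emph{Case 1: there are good points of arbitrarily large height.}
Take such a point $x$, and choose positive roots for which $\im\pr(x)$ is dominant. If the height is large enough, some simple root is very large on $\im\pr(x)$. Let $\Phi'\subset\Phi$ consist of the roots that do not involve this simple root. The two paths then project into
$$
U=\{z\in V: r(\im z)>0\text{ for all positive }r\notin\Phi'\}.
$$
Let $W'_0$ and $Q'$ be the Weyl group and the coroot lattice of $\Phi'$. An element of $W_0\ltimes\Lambda$ that moves a point of $U$ into $U$ lies in $W_0'\ltimes\Lambda$, and so it preserves $U$. Hence $\alpha$ and $\beta$ preserve the component $\tilde U$ of $\pr^{-1}(U)$ that contains $x$.

Only the mirrors of $W'=W_0'\ltimes Q'$ meet $U$, and $U\cap Y$ is homotopy equivalent to the complement of these mirrors in $V$. Let $X'$ be the corresponding ramified cover of $V$. It is CAT(0).

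A $W'$-invariant convex function on $V$ remains convex on $X'$. Indeed, near any point of a geodesic, averaging over the stabilizer bounds the function from below by its value on the projection of the geodesic to the stratum. This projection is a straight line. So the preimage of $U$ in $X'$ is convex. It maps onto $\tilde U$ by a local isometry, which is injective because $X$ is CAT(0).

The stabilizer of $\tilde U$ in $A\rtimes\Theta$ is therefore $A'\rtimes(\Lambda/Q')$, where $A'$ is the Artin group of $W'$. The components of the graph of $A'$ are affine and smaller than $S$, and $\Lambda/Q'$ acts on each of them by special automorphisms. The images of $\alpha$ and $\beta$ in $\Lambda/Q'$ differ by a torsion element of $Q/Q'\cong\Z$, so they are equal. By induction, $\alpha$ and $\beta$ are conjugate under $A'\subset A$.

\smallskip\noindent
\emph{Case 2: all good points have height at most $R_0$.}
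Apply Proposition~\ref{prop:affine} with $R=R_0+3C$. Take $\kappa$ so small that the chosen families still have length less than $C$. Let $\cT$ be the space of triples $(x,c,c')$, where $c$ and $c'$ are local $d_\kappa$-geodesics of length at most $C$ from $x$ to $\alpha x$ and to $\beta x$. Every such $x$ is good, so all these paths lie in the complete set of height at most $R_0+2C$.

By \S\ref{ss:geod}, the map $(x,c,c')\mapsto x$ identifies $\cT$ locally with a closed convex set. So each component of $\cT$ is a complete locally CAT($-\epsilon^2$) length space. Straightening the chosen families shows that $g$ preserves a component.

The displacement of $g$ is bounded from below on this component. So a lift of $g$ to its universal cover has an axis. The axis gives a $g$-invariant local geodesic $\ell(s)$ in $X$, with local geodesics $c_s$ from $\ell(s)$ to $\alpha\ell(s)$ and $c'_s$ from $\ell(s)$ to $\beta\ell(s)$.

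The length of $c_s$ is a convex periodic function of $s$, so it is constant. Negative curvature excludes flat quadrilaterals, so $c_s$ runs along $\ell$. Thus $\alpha\ell(s)=\ell(s+\tau)$ for some $\tau$, and likewise $\beta\ell(s)=\ell(s+\tau')$. If $\tau\ne\tau'$, then $\alpha^k=\beta^k$ forces $\ell$ to be periodic. In that case $g$ has a bounded orbit in $X$, and hence a fixed point, contrary to the hypothesis. So $\alpha$ and $\beta$ agree on $\ell$, and Lemma~\ref{lem:red} applies.
\end{proof}

We turn to elements with fixed points. Write $X^P$ for the fixed set of $P$.

\begin{lemma}\label{lem:generic}
Let $X$ belong to a connected graph of finite or affine type, and let $P$ be a proper parabolic subgroup. Let $\eta=R_\theta\alpha$, where $\alpha\in A\rtimes\Aut(S)$ normalizes $P$, and $\theta=0$ in affine type. If $\eta$ has finite order on $X^P$, then it fixes a point $x$ with $P_x=P$.
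\end{lemma}

\begin{proof}
We use induction on the rank. In rank one, $\eta$ is a rotation of finite order, so it is trivial.

In affine type, $\eta$ fixes a point of the convex set $X^P$. In finite type, the image of $X^P\setminus\{0\}$ in $\cH$ is the fixed set of $P$, by the remark after Proposition~\ref{prop:finite}. So $\eta$ fixes a point of this image. It acts on the fibre by a rotation of finite order, and hence trivially. In both cases $\eta$ fixes a point $x$ with $P\subset P_x\ne A$. Choose $x$ so that $P_x$ is minimal.

Near $x$ we have $X=L\times\prod X_j$, $P_x=\prod A_j$ and $P=\prod P_j$, and $\eta$ permutes the factors. Suppose that $P_j\ne A_j$ for some $j$. The first power of $\eta$ that preserves $X_j$ satisfies the hypotheses of the lemma for $X_j$ and $P_j$. So it fixes a nonzero point of $X_j^{P_j}$. The $\eta$-translates of that point are the coordinates of a fixed point of $\eta$ in $X^P$ with a smaller stabilizer. This is a contradiction.
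\end{proof}

By a \emph{colouring} of $I$ we mean one that is preserved by the opposition involution of each component. The next lemma is a statement about Coxeter groups. For Weyl groups, its uncoloured case $\zeta=1$ is close to Solleveld's theorem on conjugacy of Levi subgroups \cite{Sol20}.

\begin{lemma}\label{lem:colour}
Let $S$ be of finite or affine type. Let $\phi$ be admissible, and trivial in types $\ty A_n$ and $\ty E_6$. Let $I\subsetneq S$ be coloured, and let $w,w'\in W\phi$ permute $\Pi_I$, preserving colours. Suppose that $wz=\zeta z$ and $w'z'=\zeta z'$ for points $z,z'\in V$ with stabilizer $W_I$, where $\zeta=1$ in affine type. Then $w'=uwu^{-1}$ for some $u\in W$ that permutes $\Pi_I$ and preserves colours.
\end{lemma}

\begin{proof}
\emph{Classical finite types.}
The set $I$ divides the coordinates into blocks. In type $\ty A$, the colour-preserving stabilizer of $\Pi_I$ is a product of symmetric groups, each permuting the blocks of one coloured pattern. In each factor, $w$ and $w'$ have regular $\zeta$-eigenvectors, so Theorem~\ref{thm:spr} applies.

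In type $\ty B_n$ with $n\ge3$, and in type $\ty D_n$ with $\phi^2=1$, we work in $W(\ty B_n)\supset W\phi$. The stabilizer is a product of groups $W(\ty B_m)$ of signed permutations of blocks, and the same argument applies to these factors. In type $\ty D$ there may be one exceptional factor. It is either the group that swaps the fork of a block of zero coordinates, or the factor permuting the singleton blocks, where the eigenvectors may be only $\ty D_m$-regular. In that factor, $w$ and $w'$ have the same parity of sign changes, since the parity is determined by $\phi$ and the other factors. So they are conjugate there as well.

If the resulting $u$ is not in $W(\ty D_n)$, then some factor contains an odd element. That factor also contains an odd element commuting with $w$. We can take the fork swap, or a negative cycle of $w$, or $-1$ on the support of a positive cycle; a positive cycle has odd length, by regularity. We correct $u$ by this element.

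\smallskip\noindent
\emph{Other finite types.}
Let $\bar w,\bar w'$ be the induced permutations of $I$. Suppose that $\bar w=\bar w'$. Then $w$ and $w'$ lie in one coset of the pointwise stabilizer of $\Pi_I$. This is a reflection group for which $z$ and $z'$ are regular, so Theorem~\ref{thm:spr} applies. Hence it suffices to conjugate $\bar w$ to $\bar w'$.

In rank two there is nothing to do. In type $\ty F_4$ with $\phi\ne1$, both permutations exchange the two classes of reflections. So $|I|$ is $0$ or $2$, and $\bar w=\bar w'$.

In type $\ty D_4$ with $\phi$ of order three, the three classes of subsets of type $2\ty A_1$ are permuted cyclically by $\phi$, and so are those of type $\ty A_3$. This excludes these two types for $I$, and it determines $\bar w$ when $I=3\ty A_1$. If $I=\ty A_2$, the stabilizer of $\Pi_I$ in $W$ has order two and acts by $\pm1$ on the plane fixed by $W_I$. If $w'\ne w$, then $w$ has eigenvalues $\pm\zeta$ on this real plane. This gives $w^4=1$, which is impossible in $W\phi$.

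There remain the exceptional types with $\phi=1$. Let $d$ be the order of $\zeta$. The element $w^d$ lies in $W_I$ and preserves $\Pi_I$, so $w^d=1$. If the scalar $\zeta$ belongs to $W$, then $w^{-1}w'\in W_I$, and so $w=w'$. We may therefore assume that $d\ge3$, or that $d=2$ in type $\ty E_6$.

Refine the colour classes to the orbits of $\langle\bar w,\bar w'\rangle$, and take roots of unit length. Choose $y$ in the span of $\Pi_I$ whose inner product with a simple root of $I$ is close to $1$ and depends, injectively, only on the colour of that root. Among the roots of $W_I$, only the simple ones take these values. Both $w$ and $w'$ fix $y$, and $z,z'$ are regular for the stabilizer $W_y$. So $w'=vwv^{-1}$ for some $v\in W_y$.

For $0<j<d$, a root fixed by $w^j$ is orthogonal to $z$, and so it is a root of $W_I$. Hence $v$ carries the elements of $\Pi_I$ fixed by $w^j$ to those fixed by $w'^j$, and it preserves their colours. If $\bar w$ has order less than $d$, we can take $u=v$. In any case, $\bar w$ and $\bar w'$ have the same cycle type on each colour class, so they agree on classes of size at most two.

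A larger class $O$ occurs only in type $\ty E$, and there is at most one. We use Howlett's tables \cite{How80} for the permutations of $I$ induced by $W$. There are two possibilities.
\begin{itemize}
\item[(a)] The class $O$ consists of three or four isolated vertices, or of the three ends of a component $\ty D_4$. Then every permutation of $O$, extended by the identity, is induced by $W$. It is realized in a subsystem $\ty A_5$, $\ty A_7$ or $\ty E_6$ orthogonal to the other components. So we can conjugate $\bar w$ to $\bar w'$.
\item[(b)] The class $O$ consists of the four ends of $2\ty A_2$ or $2\ty A_3$. This does not occur in $\ty E_6$, where only a group of order two is induced. So $\bar w$ has order $d\ge3$. It is therefore a $4$-cycle on $O$, and $\bar w'=\bar w^{\pm1}$. A subsystem $\ty E_6$ or $\ty A_7$ provides an involution that exchanges the two components and fixes the rest of $I$. This involution conjugates $\bar w$ to $\bar w^{-1}$.
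\end{itemize}

\noindent
\emph{Affine types.}
We may take $z$ real. Then $w$ preserves the alcove at $z$ on which $\Pi_I$ is positive. So $(w,I)$ is conjugate under $W$ to $(\phi,J)$, for a $\phi$-invariant coloured subset $J$. Likewise $(w',I)$ is conjugate to $(\phi,J')$. Some $u\in W$ carries $\Pi_J$ to $\Pi_{J'}$ with their colours, and we must find such an element in the centralizer $W^\phi$. We may assume that $\phi\ne1$.

In type $\af A_{n-1}$, the group $W$ consists of the $n$-periodic permutations of $\Z$ with average displacement zero. Let $\phi$ have order $d$. Then $J$ and $J'$ are $n/d$-periodic partitions of $\Z$ into coloured blocks. They contain equally many blocks of each pattern per period, so an $n/d$-periodic permutation $u'$ carries $J$ to $J'$. Its average displacement equals that of $u^{-1}u'$. This is the net number of integers moved across a cut between blocks, so it is an integer combination of block sizes. Translating one periodic family of blocks by $n/d$ preserves $J$, and has average displacement equal to the size of those blocks. So we can correct $u'$ to an element of $W^\phi$.

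In types $\af B_n$, $\af C_n$ and $\af D_n$, let $W^+$ be the group generated by the permutations of the coordinates and by $t_0:x_1\mapsto-x_1$ and $t_n:x_n\mapsto1-x_n$. It contains $W$, and $t_0,t_n$ swap the forks of $S$ where these are present. Put $t=t_0t_n$. Up to fork swaps, a subset of $S$ divides the coordinates into two end blocks, on which its face has $x_i=0$ and $x_i=\frac12$, and a string of free blocks. The subsets $J$ and $J'$ have the same coloured end blocks and the same multiset of coloured free blocks.

Suppose that $\phi=t_0$, $\phi=t$ or $\phi^2=t$. Then $J$ and $J'$ are invariant, with their colours, under each fork swap. At a fork that they do not contain, we count the extreme coordinate as an end block. If $\phi$ does not reverse the graph, every rearrangement of the string commutes with $\phi$. If it does, the two strings are palindromes, and they differ by a symmetric rearrangement, which commutes with $\phi$. The last argument also settles type $\af C_n$.

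In the remaining classical case, $S=\af D_n$ with $n$ even, and we may take $\phi$ to be $x_i\mapsto\frac12-x_{n+1-i}$. Symmetric rearrangements show that $J'\in W^\phi J$ or $J'\in W^\phi tJ$. So we may assume that $J'=tJ\ne J$. The stabilizer of the coloured set $J$ in $W^+$ is then generated by rearrangements and by the reflections $x\mapsto-x$ and $x\mapsto1-x$ of whole free blocks. This stabilizer meets $Wt$, so some free block has odd size. It is not the middle block, since $n$ is even. Apply $x\mapsto-x$ to this block and $x\mapsto1-x$ to its mirror image. The resulting element lies in $Wt$, preserves $J$, and commutes with $\phi$. Its product with $t$ is the required element.

In type $\af E_6$, the $\phi$-orbits form a graph $\af G_2$. The nonempty invariant proper subsets have types $\ty A_1$, $3\ty A_1$, $4\ty A_1$, $\ty D_4$ and $3\ty A_2$. Only $3\ty A_1$ occurs twice, and its two copies are conjugate under $W^\phi$ across the simple bond. In each case the invariant colouring is determined by its isomorphism class.

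In type $\af E_7$, the orbits form a graph $\af F_4$. Denote them, in order, by $a,b,c,o,f$, where $a,b,c$ are pairs of vertices. Up to exchanges across the simple bonds $ab$, $bc$ and $of$, the nonempty invariant proper subsets are
\begin{gather*}
a,\ o;\qquad ab,\ ac,\ ao,\ co,\ of;\qquad abc,\ abo,\ aco,\ acf,\ aof,\ bco,\ cof;\\
abco,\ abcf,\ abof,\ acof,\ bcof .
\end{gather*}
Their graphs in $S$ are pairwise non-isomorphic. Two isomorphic invariant colourings of one of them can differ only by exchanging $a$ and $c$, in $ac$ or in $acf$. This exchange is realized in the subgroup of $W^\phi$ of type $abc$.
\end{proof}

Colourings cannot distinguish the subgroup of order three in $\Aut(\ty D_4)$ from the whole group. The next lemma covers this case.

\begin{lemma}\label{lem:D4}
Assume Theorem~\ref{thm:main} for $K=\ty D_4$. Let $\psi,\tau\in\Aut(K)$ have orders three and two. If $a\in A_K$ satisfies $a=x^k=y^k$ with $x\in A_K\psi$ and $y\in A_K\psi^{-1}$, then $\tau(a)$ is conjugate to $a$ in $A_K$.
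\end{lemma}

\begin{proof}
The class of $a$ is $\psi$-invariant, so it suffices to treat any one involution $\tau$. Let $s_2$ be the central vertex.

Suppose that $a$ has an axis in $\cH$. By Lemma~\ref{lem:axis}, the element $\eta=x^{-1}y\in A_K\psi$ fixes its preimage pointwise. By Theorem~\ref{thm:spr}, the projection of this preimage to $V$ lies in a $W_K$-translate of the plane fixed by $\psi$. That plane contains only finitely many non-regular lines, and the projection is connected and not contained in a line. So $\eta$ fixes a regular point, and $\eta^3=1$. By Theorem~\ref{thm:main}, $\eta$ is conjugate to $\psi$. Since $\eta$ commutes with $a$, a conjugate of $a$ is fixed by $\psi$. The fixed subgroup of $\psi$ is generated by $s_2$ and $s_1s_3s_4$ \cite{Mic99}, so it is fixed by $\tau$.

Otherwise, some power of $a$ has the form $a'\Delta^{2j}$, where $a'$ lies in a proper parabolic subgroup. By Theorem~\ref{thm:main}, it suffices to show that $\tau(a')$ is conjugate to $a'$. We may assume that the smallest parabolic subgroup containing $a'$ is $A_J$. If $J$ lies in a subgraph $\ty A_3$, then some involution $\tau$ acts on $A_J$ as conjugation by the Garside element of that subgraph. If not, then $J=\{s_1,s_3,s_4\}$. The element $x$ normalizes $A_J$, and it permutes the three generators cyclically, because their three pairs are not conjugate in $W_K$. Since $x$ commutes with $a'$, the element $a'$ is a power of $s_1s_3s_4$.
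\end{proof}

\begin{lemma}\label{lem:ell}
Let $\alpha,\beta$ be as in Theorem~\ref{thm:main}, with $\phi=1$ in types $\ty A_n$ and $\ty E_6$. Suppose that $g=\alpha^k$ fixes a point of $\cH$ in finite type, or a point of $X$ in affine type. Then $\alpha$ and $\beta$ are conjugate under $A$.
\end{lemma}

\begin{proof}
After replacing $k$ by a multiple, we have $g=a\Delta^{2j}$, where $a$ lies in a proper parabolic subgroup of $A$. In affine type we put $j=0$ and omit $\Delta$. Let $P$ be the smallest parabolic subgroup containing $a$. We may assume that $P=A_I$.

Both $\alpha$ and $\beta$ commute with $a$, so they normalize $P$. Write them as in \eqref{eq:ribbon}, and let $w,w'\in W\phi$ be the resulting elements that permute $\Pi_I$. Put $\theta=-2\pi j/k$. Then $(R_\theta\alpha)^k=(R_\theta\beta)^k=a$. By Lemma~\ref{lem:generic}, $R_\theta\alpha$ and $R_\theta\beta$ fix points $x$ and $x'$ with stabilizer $P$.

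Let $\Gamma\subset\Aut(I)$ be generated by $w$, $w'$ and the opposition involutions of the components. It preserves the $P$-conjugacy class of $a$. Colour $I$ by the orbits of $\Gamma$, and apply Lemma~\ref{lem:colour} to $\pr(x)$ and $\pr(x')$, with $\zeta=e^{-i\theta}$. Let $u$ be the resulting element, and let $\gamma\in A$ be its positive lift.

The points $\pr(\gamma x)$ and $\pr(x')$ lie in the set
$$
\{z\in V: W_z=W_I,\ w'z=\zeta z\}.
$$
This set is a complement of hyperplanes in a complex affine space, so it is connected. Join the two points in it, and lift the path starting from $\gamma x$. The lift is fixed pointwise by $R_\theta\gamma\alpha\gamma^{-1}$, and all its points have stabilizer $P$.

A pure element carries the endpoint of the lift to $x'$, and so normalizes $P$. By \eqref{eq:ribbon}, we may choose this element to centralize $P$. Multiply $\gamma$ by it. Then $\gamma$ still acts on $I$ as $u$ does, and both $R_\theta\gamma\alpha\gamma^{-1}$ and $R_\theta\beta$ fix $x'$. Hence
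$$
\gamma\alpha\gamma^{-1}\in P\beta,\qquad(\gamma\alpha\gamma^{-1})^k=u(a)\Delta^{2j}.
$$
By Lemma~\ref{lem:red}, it remains to show that $u(a)$ is conjugate to $a$ in $P$.

We check this on each component $K$ of $I$, writing $a_K$ for the $K$-component of $a$. Since $u$ preserves colours, we have $uK=\lambda K$ for some $\lambda\in\Gamma$. The automorphism $\lambda^{-1}u$ of $K$ preserves the orbits of the group $\Gamma_K$ induced on $K$ by its stabilizer in $\Gamma$. So it belongs to $\Gamma_K$, unless $K=\ty D_4$ and $\Gamma_K$ has order three. If it belongs to $\Gamma_K$, then $u(a_K)$ is conjugate to $a_{uK}$, as required.

In the exceptional case $S$ is of type $\ty E$ or $\af E$, since triality is not induced in the classical types. So $K$ is the only component of type $\ty D_4$. The elements $w$ and $w'$ are conjugate by $u$, so both act on $K$ with order three. We may assume that $u$ acts on $K$ as an involution $\tau$.

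Write $\gamma\alpha\gamma^{-1}=p_1r$ and $\beta=p_2r$, where $r$ acts on $K$ as an automorphism $\psi$ of order three. The element $r^k\Delta^{-2j}$ lies in $P$ and permutes $K$. Since $\ty D_4$ has no nontrivial inner graph automorphism, we have $\psi^k=1$, and the $K$-component $c$ of $r^k\Delta^{-2j}$ is central in $A_K$. Therefore
$$
(p_{2,K}\psi)^k=a_Kc^{-1},\qquad(p_{1,K}\psi)^k=\tau(a_Kc^{-1}).
$$
Applying $\tau$ to the second equation gives a $k$-th root of $a_Kc^{-1}$ in $A_K\psi^{-1}$. By Lemma~\ref{lem:D4}, $\tau(a_K)$ is conjugate to $a_K$.
\end{proof}

We can now finish the induction.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
The case $|S|=1$ is trivial. By Lemma~\ref{lem:comp}, we may assume that $S$ is connected with $|S|\ge2$, and that the theorem holds for all graphs with smaller components. Put $g=\alpha^k=\beta^k$.

Suppose that $S$ is of finite type. In types $\ty A_n$ and $\ty E_6$, a nontrivial $\phi$ acts as conjugation by $\Delta$. Multiplying $\alpha$ and $\beta$ by the central element $\Delta^{-1}\phi$ reduces us to $\phi=1$. By Proposition~\ref{prop:finite}, $g$ has an axis or a fixed point in $\cH$. In the first case we use Lemmas~\ref{lem:axis} and~\ref{lem:red}, and in the second case Lemma~\ref{lem:ell}.

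If $S$ is affine, we use Lemma~\ref{lem:ell} or Lemma~\ref{lem:aff}, according as $g$ does or does not fix a point of $X$.

Finally, suppose that $S$ is indefinite, so that $\phi=1$. By Proposition~\ref{prop:complex}, $\cX_S$ is CAT($-1$). If $g$ fixes a point, then it lies in a proper parabolic subgroup. By Lemma~\ref{lem:par}(ii), so do $\alpha$ and $\beta$, and the induction hypothesis applies. Otherwise $g$ has a unique axis. Both $\alpha$ and $\beta$ translate it by the same amount, and Lemma~\ref{lem:red} completes the proof.
\end{proof}

\begin{thebibliography}{CGGW19}

\bibitem[AKP24]{AKP24} S.~Alexander, V.~Kapovitch and A.~Petrunin, \emph{Alexandrov geometry: foundations}, Grad. Stud. Math. 236, Amer. Math. Soc., 2024.

\bibitem[All13]{All13} D.~Allcock, \emph{Completions, branched covers, Artin groups and singularity theory}, Duke Math. J. 162 (2013).

\bibitem[Aro67]{Aro67} D.~G.~Aronson, \emph{Bounds for the fundamental solution of a parabolic equation}, Bull. Amer. Math. Soc. 73 (1967).

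\bibitem[Bes15]{Bes15} D.~Bessis, \emph{Finite complex reflection arrangements are $K(\pi,1)$}, Ann. of Math. 181 (2015).

\bibitem[BP23]{BP23} M.~Blufstein and L.~Paris, \emph{Parabolic subgroups inside parabolic subgroups of Artin groups}, Proc. Amer. Math. Soc. 151 (2023).

\bibitem[Bow95]{Bow95} B.~H.~Bowditch, \emph{Notes on locally CAT(1) spaces}, in Geometric group theory, de Gruyter, 1995.

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Cao92]{Cao92} H.-D.~Cao, \emph{On Harnack's inequalities for the K\"ahler--Ricci flow}, Invent. Math. 109 (1992).

\bibitem[CD95]{CD95} R.~Charney and M.~Davis, \emph{The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups}, J. Amer. Math. Soc. 8 (1995).

\bibitem[CLL15]{CLL15} R.~Corran, E.-K.~Lee and S.-J.~Lee, \emph{Braid groups of imprimitive complex reflection groups}, J. Algebra 427 (2015).

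\bibitem[CHL05]{CHL05} W.~Couwenberg, G.~Heckman and E.~Looijenga, \emph{Geometric structures on the complement of a projective arrangement}, Publ. Math. IH\'ES 101 (2005).

\bibitem[CGGW19]{CGGW19} M.~Cumplido, V.~Gebhardt, J.~Gonz\'alez-Meneses and B.~Wiest, \emph{On parabolic subgroups of Artin--Tits groups of spherical type}, Adv. Math. 352 (2019).

\bibitem[CMV23]{CMV23} M.~Cumplido, A.~Martin and N.~Vaskou, \emph{Parabolic subgroups of large-type Artin groups}, Math. Proc. Cambridge Philos. Soc. 174 (2023).

\bibitem[Deo82]{Deo82} V.~Deodhar, \emph{On the root system of a Coxeter group}, Comm. Algebra 10 (1982).

\bibitem[Gar24]{Gar24} O.~Garnier, \emph{Uniqueness of roots up to conjugacy in circular and hosohedral-type Garside groups}, J. Group Theory (2024).

\bibitem[God03]{God03} E.~Godelle, \emph{Normalisateur et groupe d'Artin de type sph\'erique}, J. Algebra 269 (2003).

\bibitem[Gon03]{Gon03} J.~Gonz\'alez-Meneses, \emph{The $n$th root of a braid is unique up to conjugacy}, Algebr. Geom. Topol. 3 (2003).

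\bibitem[Ham93]{Ham93} R.~Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. 1 (1993).

\bibitem[HL10]{HL10} G.~Heckman and E.~Looijenga, \emph{Hyperbolic structures and root systems}, arXiv:1003.5522.

\bibitem[How80]{How80} R.~Howlett, \emph{Normalizers of parabolic subgroups of reflection groups}, J. London Math. Soc. 21 (1980).

\bibitem[LL10]{LL10} E.-K.~Lee and S.-J.~Lee, \emph{Uniqueness of roots up to conjugacy for some affine and finite type Artin groups}, Math. Z. 265 (2010); arXiv:0711.0091.

\bibitem[vdL83]{vdL83} H.~van der Lek, \emph{The homotopy type of complex hyperplane complements}, Ph.D. thesis, Nijmegen, 1983.

\bibitem[Mic99]{Mic99} J.~Michel, \emph{A note on words in braid monoids}, J. Algebra 215 (1999).

\bibitem[Ope26]{Ope26} OpenAI, \emph{Parabolic intersections in Artin groups}, preprint, 2026, github.com/openai/math.

\bibitem[PP16]{PP16} D.~Panov and A.~Petrunin, \emph{Ramification conjecture and Hirzebruch's property of line arrangements}, Compos. Math. 152 (2016).

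\bibitem[Par97]{Par97} L.~Paris, \emph{Parabolic subgroups of Artin groups}, J. Algebra 196 (1997).

\bibitem[She18]{She18} D.~Shen, \emph{Geometric structures on the complement of a toric mirror arrangement}, arXiv:1808.10252.

\bibitem[Sol20]{Sol20} M.~Solleveld, \emph{Conjugacy of Levi subgroups of reductive groups and a generalization to linear algebraic groups}, J. Pure Appl. Algebra 224 (2020).

\bibitem[Spr74]{Spr74} T.~A.~Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. 25 (1974).

\end{thebibliography}

\end{document}
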